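\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\sm}{\mathcal{C}^\infty}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}

\title{\textbf{On modular symbols and the cuspidal cohomology of $GL(n)$}}
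\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a congruence subgroup of $SL(n,\Z)$, with $n\geq 3$. For any algebraic coefficient system, we determine the cuspidal classes of lowest degree $\lfloor n^2/4\rfloor$ on which the modular symbols of Ash and Borel all vanish. When $n=2m+1$, only the zero class has this property: the symbols of the Levi subgroup $GL(m)\times GL(m)\times GL(1)$ detect all cuspidal classes of this degree. When $n=2m$, the same holds for $GL(m)\times GL(m-1)\times GL(1)$, except for those eigenclasses, if there are any, whose twisted critical $L$-values all vanish. The main point is that a Bump-Friedberg integral at the edge of the critical strip is a limit of periods over these Levi subgroups. This also shows that if $\pi$ is a unitary cuspidal representation of $GL(2m+1)$ which is not self-dual, then $L(1/2,\pi\times\sigma)L(1/2,\sigma)\neq 0$ for some cuspidal representation $\sigma$ of $GL(2m)$ of symplectic type.
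\end{abstract}

\section{Introduction}

Let $\Gamma$ be a torsion-free congruence subgroup of $SL(n,\Z)$, with $n\geq 3$, and let $X_n$ be the space of Euclidean metrics on $\R^n$ up to scaling. To a decomposition of $\Q^n$ into subspaces of dimensions $n_1,\dots,n_k$, Ash and Borel attach in \cite{AB} a locally finite cycle of $\Gamma\bs X_n$, made of the metrics for which these subspaces are orthogonal. It is called a modular symbol of type $(n_1,\dots,n_k)$. It is an old problem to find which part of the homology such cycles generate (see \cite{Ash}, and the introduction of \cite{Br}, which refers to a question of Mazur), and in particular which cuspidal classes they detect. The symbols of type $(1,\dots,1)$ generate the homology in their degree by \cite{AR}, but this degree carries no cuspidal cohomology when $n\geq 4$. Those with two unequal blocks vanish on cuspidal classes by \cite{AGR} and \cite{FJ}. Those of type $(m,m)$ see only representations of symplectic type (\cite{FJ}, \cite{AG}, \cite{S2}). As far as we know, for odd $n\geq 5$, no cuspidal class was known to have a nonzero integral over an Ash-Borel symbol.

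Here we treat all remaining types, with coefficients of any highest weight $\lambda$ (Theorem \ref{main}). Only one of them matters, namely $(m,m,1)$ if $n=2m+1$ and $(m,m-1,1)$ if $n=2m$. Its dimension is the lowest degree $\lfloor n^2/4\rfloor$ of cuspidal cohomology. We show that \emph{every nonzero cuspidal class of this degree has a nonzero integral over a symbol of this type}, if $n$ is odd, or if $n=2m$ and $\lambda_m>\lambda_{m+1}$. If $n=2m$ and $\lambda_m=\lambda_{m+1}$, we show that an eigenclass is detected exactly when one of its central $L$-values, twisted by a Dirichlet character of suitable parity, is nonzero. This condition always holds for $n=4$ by \cite{RY}. It is expected to hold for even $n\geq 6$ as well, but we do not prove it.

The proof has two ingredients. The first is global: the Bump-Friedberg integral which represents $L(1,\pi,\Lambda^2)$ times a standard $L$-value is a limit of periods over our Levi subgroup, so that these periods cannot all vanish when it is nonzero (Theorem \ref{global}). A related phenomenon appears in \cite{Br}, where an Eisenstein class of $SL(a)$ is the constant term of a generating series of symbols of type $(a-1,1)$. The second is the non-vanishing of the resulting archimedean integral on the cohomological vector (Theorem \ref{arch}). The analytic theory of archimedean Bump-Friedberg integrals was recently established in \cite{JLS}, but we proceed differently. We reduce to Sun's non-vanishing theorem for $GL(n)\times GL(n-1)$, using harmonic dual forms as in \cite{TW}, and a Fourier transform argument of the kind used for $p$-adic linear periods in \cite{M} and \cite{LM}.

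The global ingredient is valid over any number field, and it also gives a simultaneous non-vanishing result for central values on $GL(2m+1)\times GL(2m)$ and $GL(2m)$ (Theorem \ref{central}). For $m=1$, results of this type are due to Li \cite{Li} and Nunes \cite{N}. In the higher rank results of \cite{JN}, the varying representation is not required to be symplectic.

\subsection{Notations}

We set $G_n=GL(n)$, and view $G_k$ as the upper left corner of $G_n$ for $k\leq n$. We write $Z_n$ for the centre of $G_n$, $N_n$ for its upper triangular unipotent subgroup, and $\delta_n$ for the modulus character of the Borel subgroup. For a diagonal matrix $z$, we set $y_i=z_i/z_{i+1}$. A nontrivial additive character $\psi$ is fixed, and it defines a generic character of $N_n$ in the usual way. Throughout,
$$m=\lfloor n/2\rfloor,\qquad a=n-m,\qquad b_n=\lfloor n^2/4\rfloor,$$
and $\kappa$ is equal to $1$ if $n$ is odd and to $1/2$ if $n$ is even.

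Let $H_n\simeq G_a\times G_m$ be the centraliser of $\diag(1,-1,1,-1,\dots)$. An element $h$ of $H_n$ has a block $h_1$ on the odd indices and a block $h_2$ on the even ones. We call $h_*$ the block containing the index $n$. It has size $a$, and $e$ will be the row vector $(0,\dots,0,1)$ of length $a$. We set
$$R_n=\{h\in H_n,\ eh_*=e\},\qquad L_n=H_{n-1}\times Z_n\subset H_n.$$
Thus $L_n$ is a Levi subgroup of type $(m,m,1)$ if $n$ is odd, and $(m,m-1,1)$ if $n$ is even. A pair $\chi=(\chi_1,\chi_2)$ of local or Hecke characters defines the character $\chi(h)=\chi_1(\det h_1)\chi_2(\det h_2)$ of all the groups $H_k$. We say that $\chi$ has \emph{exponent} $t\in\R$ if $|\chi_1|=|.|^t$ and $|\chi_2|=|.|^{-t}$.

Over a number field $F$ with adele ring $\A$, we write $[G]=G(F)\bs G(\A)$. Global $L$-functions are complete unless a superscript indicates omitted places. Archimedean representations are smooth, Fr\'echet and of moderate growth, and linear forms on them are continuous. A superscript $0$ denotes an identity component, and $\R_+$ is the group of positive real scalar matrices. We will often use that a cusp form decays rapidly on $[L]$ modulo $Z_n(\A)$, for any Levi subgroup $L$.

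\subsection{Whittaker functions and Bump-Friedberg integrals}\label{BFsection}

Let $\pi$ be an irreducible generic unitary representation of $G_n$ over a local field $F$ of characteristic zero, with Whittaker model $\W(\pi)$. There is $\theta<1/2$ such that for all $A>0$, we have
\begin{equation}\label{bound}
|W(zk)|\leq p_A(W)\,\delta_n^{1/2}(z)\prod_{i<n}|y_i|^{-i\theta}(1+|y_i|)^{-A}
\end{equation}
for $W\in\W(\pi)$, $z$ diagonal and $k$ in the standard maximal compact subgroup, where $p_A$ is a continuous seminorm (\cite{BP1}, Sections 2.5 and 2.6). Moreover the restrictions to $G_{n-1}$ of the elements of $\W(\pi)$ contain $\sm_c(N_{n-1}\bs G_{n-1},\psi)$ (\cite{BZ}, \cite{J}).

Let $\chi$ have exponent $t\geq 0$. We set
$$\ell(W,\chi)=\int_{N_{n-1}\cap H_{n-1}\bs H_{n-1}}W(h)\chi(h)dh.$$
The quotient of $\delta_n^{1/2}$ by the modulus character of the Borel subgroup of $H_{n-1}$ is $\prod|y_i|^{\lceil i/2\rceil}$ if $n$ is odd, and $\prod|y_i|^{i/2}$ if $n$ is even. So by the two facts above, the integral converges absolutely, and $\ell(.,\chi)$ is a nonzero element of $\Hom_{R_n}(\pi,\chi^{-1})$. We can thus define a smooth function $f_W$ on $F^a-\{0\}$ by
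$$f_W(eh_*)=\chi(h)\ell(\pi(h)W,\chi),\qquad h\in H_n.$$
For a Schwartz function $\Psi$ on $F^a$, the local Bump-Friedberg integral is
$$Z(s,W,\Psi)=\int_{N_n\cap H_n\bs H_n}W(h)\Psi(eh_*)\chi(h)|\det h_*||\det h|^sdh.$$
By (\ref{bound}) it converges absolutely on a neighbourhood of the half-plane $Re(s)\geq 0$. For a suitable Haar measure,
\begin{equation}\label{Zzero}
Z(0,W,\Psi)=\int_{F^a}\Psi(x)f_W(x)dx.
\end{equation}
In these notations, the global result of \cite{BF} reads as follows.

\begin{prop}\label{BF}
Let $F$ be a number field, $\pi$ a unitary cuspidal representation of $G_n(\A)$, and $\varphi\in\pi$ a form with Whittaker function $\prod W_v$. Let $\Psi=\prod\Psi_v$ be a Schwartz function on $\A^a$ with $\Psi(0)=\int\Psi=0$. Then
$$Z(s,\varphi,\Psi)=\int_{[H_n]}\varphi(h)\chi(h)|\det h_*||\det h|^s\sum_{x\in F^a}\Psi(xh_*)\,dh$$
converges for all $s$ and is entire. If all data are unramified outside a finite set $T$ containing the archimedean places, then for $Re(s)$ large,
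$$Z(s,\varphi,\Psi)=L^T(\kappa+s,\pi\otimes\chi_1)\,L^T(1+2s,\pi,\Lambda^2\otimes\chi_1\chi_2)\prod_{v\in T}Z(s,W_v,\Psi_v).$$
\end{prop}

For $\eta$ a unitary Hecke character, $L^T(s,\pi\otimes\eta)$ has no zero with $Re(s)\geq 1$ by \cite{JS}, and the meromorphic function $L^T(s,\pi,\Lambda^2\otimes\eta)$ has no zero with $Re(s)=1$ by \cite{Sh}. The local factors of $L(s,\pi\otimes\eta)$ have no pole with $Re(s)\geq 1/2$, so the partial and the complete standard $L$-functions have the same zeros there.

\subsection{Cohomological representations}\label{cohsection}

In this paragraph all groups are real. Let $\p_n$ be the space of symmetric matrices modulo scalars. If $M$ is a representation of $G_n$ trivial on $\R_+$, we write $H^q(M)$ for the cohomology of the relative Lie algebra complex $\Hom_{SO(n)}(\Lambda^q\p_n,M)$. The matrix $\iota=\diag(-1,1,\dots,1)$ acts on it as an involution. A nonzero eigenvector will be called a \emph{signed class}, and its eigenvalue its \emph{sign}.

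Let $L$ be a Levi subgroup containing the diagonal torus. We fix a generator $Y_L$ of the top exterior power of $\p_n\cap Lie(L)$. Since $L$ is unimodular, its complex with trivial coefficients has no nonzero coboundary in top degree. Hence if $\Lambda$ is an $L^0$-invariant linear form on $M$ and $\omega$ is a cocycle, then $\Lambda(\omega(Y_L))$ depends only on the class of $\omega$.

Let $V_\lambda$ be the algebraic representation of highest weight $\lambda_1\geq\dots\geq\lambda_n$. One says that $\lambda$ is pure of weight $w$ if $\lambda_i+\lambda_{n+1-i}=w$ for all $i$. In this case we set $V_\lambda^u=V_\lambda\otimes|\det|^{-w/2}$. There is then an irreducible tempered representation $\pi$ such that $H^*(\pi\otimes V^u_\lambda)\neq 0$, and we say that it is \emph{attached to} $\lambda$. It is unique if $n$ is even. If $n$ is odd there are two, which differ by the twist by $\sgn\circ\det$, and so have different central characters. The differentials of the complex vanish, and the cohomology is zero in degree $<b_n$. The space $H^{b_n}(\pi\otimes V^u_\lambda)$ is a line if $n$ is odd, and the sum of two lines of opposite signs if $n$ is even. For all this see \cite{Cl}, Section 3, and \cite{S1}, Section 1.

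We set $t_\lambda=0$ if $n$ is odd, and $t_\lambda=(\lambda_m-\lambda_{m+1})/2$ if $n$ is even. For $t=\pm t_\lambda$, there is a nonzero linear form $\vv_t$ on $V_\lambda$, unique up to a scalar, which transforms under $H_n$ by $(\det h_1)^{w/2+t}(\det h_2)^{w/2-t}$. For $t=0$ this is the Cartan-Helgason theorem, and for $n$ even see \cite{GR}, Section 6.3.

Suppose now that $\lambda$ and $\nu$ are pure of weight $0$, for $G_n$ and $G_{n-1}$ respectively, and that $V_\nu$ is a quotient of the restriction of $V_\lambda$. Let $B$ be a $G_{n-1}$-invariant continuous bilinear form on $\pi\times E$, for a representation $E$ of $G_{n-1}$ trivial on $\R_+$. Take classes $\omega\in H^{b_n}(\pi\otimes V_\lambda)$ and $\tau\in H^{b_{n-1}}(E\otimes V_\nu^*)$. Pull them back to the space of symmetric matrices of size $n-1$, which has dimension $b_n+b_{n-1}$. Their exterior product, contracted by $B$ and by the pairing of $V_\lambda$ with $V_\nu^*$, and evaluated on a fixed basis, is a number $\langle\omega,\tau\rangle_B$. As above it depends only on the classes. The following is Theorem A of \cite{S1}, in the form given just after its statement.

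\begin{thm}\label{sun}
Suppose that $\pi$ is attached to $\lambda$, that $E$ is irreducible and attached to $\nu$, and that $B\neq 0$. If $\omega$ and $\tau$ are signed classes whose signs have product $(-1)^n$, then $\langle\omega,\tau\rangle_B\neq 0$.
\end{thm}

\subsection{Modular symbols}\label{symbols}

Here $F=\Q$. The cuspidal cohomology with coefficients in $V=V_\lambda$ is
$$H^q_{cusp}(V)=\bigoplus_\Pi\ \Pi_f\otimes H^q(\Pi_\infty\otimes V),$$
where $\Pi$ runs over the cuspidal representations of $G_n(\A)$ such that $\R_+$ acts trivially on $\Pi\otimes V$. If $\Pi$ contributes, then $\lambda$ is pure of some weight $w$, the representation $\pi=\Pi\otimes|\det|^{w/2}$ is unitary, and $\pi_\infty$ is attached to $\lambda$ (\cite{Cl}). In degree $b_n$, we call $\Pi_f^\epsilon$ the part of sign $\epsilon$ of the summand of $\Pi$. By strong multiplicity one, the nonzero $\Pi_f^\epsilon$ are pairwise non-isomorphic irreducible modules under $G_n(\A_f)\times\{1,\iota\}$.

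A class $\omega$ and an element $g\in G_n(\A_f)$ give a closed $V$-valued form $\omega_g$ on $X_n$, by the formula $\omega_g(h\cdot Y)=h\cdot\omega(Y)(hg)$ for $h\in G_n(\R)^0$. It is invariant under a congruence subgroup.

\begin{df}
Let $L$ be a proper Levi subgroup containing the diagonal torus, $X_L$ the orbit of the standard metric under $L(\R)^0$, and $q$ its dimension. The modular symbols of $L$ are the linear forms
$$\omega\mapsto\int_{\Delta\bs X_L}\vv(\omega_g)$$
on $H^q_{cusp}(V)$. Here $g\in G_n(\A_f)$, the form $\vv\in V^*$ is fixed by the derived group $L^{der}$, and $\Delta$ is a small congruence subgroup of $L^{der}(\Q)$, the integral being divided by the covolume of $\Delta$. We call $\K_L$ the intersection of their kernels.
\end{df}

The space $\K_L$ can be described by adelic periods.

\begin{LM}\label{dictionary}
A class $\omega$ lies in $\K_L$ if and only if
\begin{equation}\label{period}
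\int_{L(\Q)\R_+\bs L(\A)}\varphi(lg)|\mu(l)|\xi(l)dl=0,\qquad\text{where }\varphi=\vv(\omega(Y_L)),
\end{equation}
for all $g\in G_n(\A_f)$, all $\vv\in V^*$ transforming under $L$ by an algebraic character $\mu$, and all characters $\xi$ of finite order of $L(\A)$ trivial on $L(\Q)$. In particular $\K_L$ is stable under $G_n(\A_f)\times\{1,\iota\}$.
\end{LM}
\begin{proof}
The eigenvectors of $L$ span the $L^{der}$-invariants of $V^*$. Let $C$ be a compact open subgroup of $L(\A_f)$, small enough for $l\mapsto\varphi(lg)$ to be right invariant under it. By strong approximation, $L(\Q)L(\R)^0C$ is a subgroup of finite index of $L(\A)$ containing $L^{der}(\A)$, and its cosets have representatives $l_0\in L(\A_f)$. The integral of $\varphi(lg)|\mu(l)|$ over the coset of $l_0$ is a nonzero multiple of the value on $\omega$ of the symbol given by $\vv$ and $l_0g$. The equivalence follows by Fourier inversion on the finite abelian group of cosets. For the last assertion, note that $\iota$ lies in $L(\R)$.
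\end{proof}

\section{Distinguished tempered representations}

In this section the base field is $\R$. Our aim is to show that $\ell$ does not vanish on the vector which computes the modular symbols of $L_n$. By a tempered representation of $G_r$, we mean the space of smooth vectors of a tempered unitary representation which has a central character, but which may be reducible. Recall that Harish-Chandra's function $\Xi$ is bounded by $\delta_r^{1/2}(z)$ times a polynomial in the $\log|y_i|$, when all $|y_i|$ are at most $1$. We begin with an estimate, proved by the method of \cite{BP2}.

\begin{LM}\label{decay}
Let $E$ be a tempered representation of $G_r$, let $MU$ be a standard parabolic subgroup, and let $\Lambda$ be a linear form on $E$ transforming under $U$ by a unitary character. There is a continuous seminorm $p$ such that $|\Lambda(zf)|\leq\Xi(z)p(f)$ for all $f\in E$, and all $z$ in the centre of $M$ with $|y_i|\leq 1$ for every $i$.
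\end{LM}
\begin{proof}
Let $\overline{P}$ be the opposite parabolic subgroup, and $k$ a large integer. A parametrix for a power of a Laplacian on $\overline P$ gives an element $D$ of its enveloping algebra, and $\phi_1,\phi_2\in\mathcal{C}_c^k(\overline P)$, such that $f=\phi_1\cdot Df+\phi_2\cdot f$ for all $f$. Choose $\phi_0\in\sm_c(U)$ with $\Lambda\circ\phi_0=\Lambda$. The convolutions $\phi_0*\phi_i$ lie in $\mathcal{C}_c^k(G_r)$. Hence $\Lambda\circ\phi_i$ is the scalar product with a vector $f_i$ of the Hilbert space, which is as differentiable as we wish if $k$ is large enough. We obtain
$$\Lambda(zf)=\big(z\cdot(\Ad(z^{-1})D)f,\,f_1\big)+(zf,f_2).$$
The element $\Ad(z^{-1})D$ stays bounded for the $z$ under consideration. The lemma follows from the bound by $\Xi$ of the coefficients of a tempered representation (\cite{CHH}).
\end{proof}

The next proposition turns an $R_r$-equivariant form into a Whittaker functional. We take a Fourier transform along each column, and use that the nonzero frequencies form a single orbit.

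\begin{prop}\label{transform}
Let $E$ be a tempered representation of $G_r$, and let $\chi$ have exponent $t\geq 0$. There is an injective linear map
$$\Hom_{R_r}(E,\chi^{-1})\rightarrow\Hom_{N_r}(E,\psi^{-1}),\qquad\Lambda\mapsto\Lambda^\psi,$$
which commutes with restriction to subrepresentations. If $\Lambda$ is $H_r$-equivariant, and $g\mapsto\Lambda(gf)$ has compact support modulo $H_r$, then
\begin{equation}\label{integralformula}
\Lambda^\psi(f)=\int_{N_r\cap H_r\bs N_r}\Lambda(uf)\psi(u)du.
\end{equation}
\end{prop}
\begin{proof}
For $1\leq j<r$, let $U_j\simeq\R^j$ be the subgroup of $N_r$ supported on the column $j+1$. Write $U_j=U_j^+\times U_j^-$, where $U_j^+=U_j\cap H_r$, and $U_j^-$ is supported on the rows $i\equiv j$ modulo $2$. Then $R_{j+1}=H_j\ltimes U_j^+$. The group $H_j$ acts on $U_j^-$ through its full linear group, and the stabiliser of $\psi_{|U_j^-}$ is $R_j$.

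Starting from $\Lambda_r=\Lambda$, we construct forms $\Lambda_j$ which transform by $\psi^{-1}$ under $U_j\cdots U_{r-1}$, and under $R_j$ by
\begin{equation}\label{character}
h\mapsto\chi(h)^{-1}\prod_{i=j}^{r-1}|\det(\Ad(h)_{|U_i^-})|.
\end{equation}
Suppose that $\Lambda_{j+1}$ is constructed, and set $\phi_f(u)=\Lambda_{j+1}(uf)$ for $u\in U_j^-$. This function has polynomial growth, with an exponent independent of $f$ and a constant continuous in $f$. Its Fourier transform $\widehat\phi_f$ is therefore a distribution of order bounded independently of $f$. By equivariance under $H_j$, the derivative of $\widehat\phi_f$ along a linear vector field is $\widehat\phi_{f'}$, for a vector $f'$ depending continuously on $f$. Linear vector fields span the tangent space away from $0$, so all derivatives of $\widehat\phi_f$ have bounded order there. By Sobolev's lemma, $\widehat\phi_f$ is a smooth function away from $0$, and its values are continuous in $f$. We define $\Lambda_j(f)$ as its value at $\psi_{|U_j^-}$. This is $\int\phi_f(u)\psi(u)du$ when $\phi_f$ is integrable, and the equivariance properties follow by change of variables. We set $\Lambda^\psi=\Lambda_1$. The product $U_{r-1}^-\cdots U_1^-$ parametrises $N_r\cap H_r\bs N_r$, which is closed in $H_r\bs G_r$, and this gives (\ref{integralformula}).

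To prove injectivity, suppose that $\Lambda_{j+1}\neq 0$ and $\Lambda_j=0$. As $H_j$ is transitive on the nontrivial characters of $U_j^-$, every $\widehat\phi_f$ is supported at $0$. So the $\phi_f$ are polynomials of bounded degree. Let $d$ be the largest degree which occurs, and $D$ a monomial of degree $d$ in $Lie(U_j^-)$ such that $\Lambda'=\Lambda_{j+1}\circ D$ is nonzero. Then $\Lambda'$ is invariant under $U_j$, and still transforms by $\psi^{-1}$ under $U_{j+1}\cdots U_{r-1}$. It is thus invariant under the unipotent radical of the parabolic subgroup of type $(j,r-j)$. For $z=\diag(yI_j,I_{r-j})$ with $0<y\leq 1$, formula (\ref{character}) for $\Lambda_{j+1}$ gives
$$|\Lambda'(zf)|=|\chi(z)|^{-1}y^{c-d}|\Lambda'(f)|\geq y^c|\Lambda'(f)|,$$
where $c$ is the number of pairs $(i,k)$ of opposite parities with $i\leq j$ and $j+2\leq k\leq r$. Allowing $k=j+1$ adds at least one pair, and gives $\lceil j(r-j)/2\rceil$ pairs in all. Hence $c<j(r-j)/2$. Since $\delta_r^{1/2}(z)=y^{j(r-j)/2}$, this contradicts Lemma \ref{decay} when $y$ tends to $0$.
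\end{proof}

With the uniqueness of Whittaker functionals, we get a multiplicity one statement.

\begin{cor}\label{mult1}
If $\pi$ is an irreducible tempered representation of $G_n$, and $\chi$ has exponent $t\geq 0$, then $\Hom_{R_n}(\pi,\chi^{-1})$ is spanned by $\ell(.,\chi)$.
\end{cor}

From now on $r=n-1$. Let $\pi$ be as in Section \ref{BFsection}, let $E$ be a tempered representation of $G_r$, and take $\Lambda\in\Hom_{H_r}(E,\chi)$ with $\chi$ unitary. We set
\begin{equation}\label{B}
B(W,f)=\int_{N_r\bs G_r}W(g)\Lambda^\psi(gf)dg.
\end{equation}
Split a diagonal matrix into the part where $|y_i|\leq 1$ and the part where $|y_i|\geq 1$. Applying Lemma \ref{decay} to the first, and moderate growth to the second, we find $A>0$ and a continuous seminorm $p$ such that
$$|\Lambda^\psi(zkf)|\leq p(f)\,\delta_r^{1/2}(z)\prod_{i<r}(1+|\log|y_i||)^A(1+|y_i|)^A.$$
We have $\delta_n^{1/2}=\delta_r^{1/2}\prod_{i\leq r}|y_i|^{i/2}$ on the torus of $G_r$. So by (\ref{bound}), the integral (\ref{B}) converges absolutely, and $B$ is a continuous $G_r$-invariant form on $\pi\times E$. When $g\mapsto\Lambda(gf)$ has compact support modulo $H_r$, Fubini's theorem and (\ref{integralformula}) give
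\begin{equation}\label{unfold}
B(W,f)=\int_{H_r\bs G_r}\ell(\pi(g)W,\chi)\Lambda(gf)dg.
\end{equation}

\begin{rem}\label{padic}
Let $\rho$ be a cuspidal representation of $G_r$ over a $p$-adic field, and $\Lambda$ a nonzero element of $\Hom_{H_r}(\rho,\chi)$. All the functions $g\mapsto\Lambda(gf)$ have compact support modulo $H_r$ by \cite{D}. So (\ref{integralformula}) defines a Whittaker functional, and (\ref{unfold}) holds. This functional is nonzero, because the $\phi_f$ above are then Schwartz functions, and a Schwartz function whose Fourier transform vanishes away from $0$ is zero. This is the argument of \cite{M}, Proposition 2.1, applied one column at a time.
\end{rem}

We will apply (\ref{unfold}) to the Thom form of the symmetric space of $H_r$. Let $\q\subset\p_r$ be the orthogonal complement of $\p_r\cap Lie(H_r)$. It has dimension $b_r$. Let $o$ be the character of $H_r/H_r^0$ given by the determinant of the action of $H_r\cap O(r)$ on $\q$. The map $(h,Y)\mapsto h\exp(Y)$ identifies $X_r$ with an $H_r$-equivariant vector bundle over $X_{H_r}$, with fibre $\q$. The invariant connection of this bundle provides a Thom form $\tau_0$. This is a closed $b_r$-form with compact support in the fibres and integral $1$ over them, such that $h^*\tau_0=o(h)\tau_0$ for $h\in H_r$.

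Let $\beta$ be a closed $H_r^0$-invariant form of complementary degree, and $Y$ a generator of the top exterior power of the tangent space at the base point. Then
\begin{equation}\label{thom}
\int_{H_r^0\bs G_r^0}(\beta\wedge\tau_0)(g\cdot Y)dg=c\,\beta(Y_{H_r})
\end{equation}
with a constant $c\neq 0$. Indeed, after dividing by a cocompact torsion-free lattice of $H_r^0/\R_+$, this is the defining property of a Thom form over a compact base. The same formula holds on $G_r/O(r)=\R_+\times X_r$ for the pullback of $\tau_0$, and then $Y_{H_r}$ is replaced by $Y_{L_n}$.

Now let $\nu$ be pure of weight $0$ for $G_r$, and $\vv'$ a nonzero $H_r$-invariant linear form on $V_\nu$. Let $E$ be the space of smooth vectors of $L^2(H_r\bs G_r,o)$. It is tempered, because the sizes of the two blocks of $H_r$ differ by at most $1$ (\cite{BK1}, Example 5.9, and \cite{BK2}, Corollary 3.3). The formula
$$\tau(Y)(g)=\tau_0(g\cdot Y)\ g^{-1}\vv'$$
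defines an $O(r)$-equivariant cocycle of degree $b_r$ with values in $E\otimes V_\nu^*$. Its components have compact support modulo $H_r$.

\begin{LM}\label{harmonic}
There are an irreducible subrepresentation $\sigma$ of $E$ attached to $\nu$, and a class $\tau_1\in H^{b_r}(\sigma\otimes V_\nu^*)$, nonzero and of sign $+1$, such that $\tau-\tau_1$ is a limit of coboundaries with values in $E\otimes V_\nu^*$.
\end{LM}
\begin{proof}
Let $\Omega$ be the Casimir operator of $SL(r)$, and $c_\nu$ its eigenvalue on $V_\nu$. By Kuga's lemma (\cite{BW}, II.2), the Laplacian $dd^*+d^*d$ of the complex is the operator $c_\nu-\Omega$ acting on $E$. This operator is essentially self-adjoint and commutes with $G_r$, so its bounded Borel functions preserve $E$ and commute with $d$. Let $P_\varepsilon$ be its spectral projector on $[-\varepsilon,\varepsilon]$. For $\varepsilon>0$, the cochain $\tau-P_\varepsilon\tau$ is the Laplacian of a cocycle, hence a coboundary. As $\varepsilon$ tends to $0$, $P_\varepsilon\tau$ tends to $\tau_1=P_0\tau$ in the topology of $E$.

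Decompose the unitary representation generated by the components of $\tau_1$ as a direct integral. Almost every constituent is tempered, has Casimir eigenvalue $c_\nu$, and carries a nonzero cochain. It therefore has nonzero cohomology (\cite{BW}, II.3.1), so it is attached to $\nu$, as $V_\nu^*\simeq V_\nu$. Its central character is that of $E$, hence the direct integral is a multiple of a single representation $\sigma$. The $O(r)$-equivariant cochains of degree $b_r$ of $\sigma\otimes V_\nu^*$ form at most a line. Thus $\tau_1$ takes its values in one copy of $\sigma\otimes V_\nu^*$.

It remains to show that $\tau_1\neq 0$. We restrict functions to $G=SL(r,\R)$, and set $H=(H_r\cap G)^0$ and $K=SO(r)$. We use gothic letters for complexified Lie algebras. The block diagonal subalgebra $\mathfrak t=\mathfrak{so}(2)^{\lfloor r/2\rfloor}$ is a Cartan subalgebra of $\mathfrak k$. It is also maximal abelian in the $(-1)$-eigenspace of the involution defining $H$. Let $\mathfrak b$ be the Borel subalgebra of $\mathfrak g$ given by a positive system of roots of $\mathfrak t$, and $\mathfrak u$ its nilradical. The involution exchanges $\mathfrak u$ and its opposite, so that $\mathfrak g=\mathfrak h\oplus\mathfrak t\oplus\mathfrak u$. It follows that $\mathfrak u\cap\p_{r,\C}$ projects isomorphically onto $\q_\C$, and that $\vv'(v_\nu)\neq 0$ for a highest weight vector $v_\nu$ of $V_\nu$ with respect to $\mathfrak b$.

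Give $V_\nu$ a $U(r)$-invariant scalar product, and let $v'$ be the vector representing $\vv'$. Let $Y_{\mathfrak u}$ and $Y_\q$ span the top exterior powers of $\mathfrak u\cap\p_{r,\C}$ and $\q$. We have just seen that the vectors $Y_{\mathfrak u}\otimes v_\nu$ and $Y_\q\otimes v'$ of $\Lambda^{b_r}\p_{r,\C}\otimes V_\nu$ are not orthogonal. The first is the highest weight vector of an irreducible $K$-module $\Upsilon$, of highest weight $\nu+2\rho-2\rho_c$. Here $\rho$ and $\rho_c$ are the half sums of the weights of $\mathfrak t$ in $\mathfrak u$ and in $\mathfrak u\cap\mathfrak k$, and $\nu$ is the weight of $v_\nu$. The second vector is fixed by $K\cap H$. Its projection to $\Upsilon$ is nonzero, so it spans $\Upsilon^{K\cap H}$, as $(K,K\cap H)$ is a compact symmetric pair.

We now use Flensted-Jensen's theorem (\cite{Fl}, in the sharp form due to Oshima, see \cite{Sch}, Chapters 7 and 8). It applies to any strictly dominant weight $\gamma$ of $\mathfrak t$ such that $\gamma+\rho-2\rho_c$ is the highest weight of a $K$-module with a nonzero $K\cap H$-fixed vector. It gives a smooth function in $L^2(H\bs G)$ which is fixed by $K\cap H$, takes the value $1$ at the identity, spans this $K$-module, and has Casimir eigenvalue $|\gamma|^2-|\rho|^2$. We take $\gamma=\nu+\rho$, for which the $K$-module is $\Upsilon$ and the eigenvalue is $c_\nu$. The orthogonal projection onto $\Upsilon$ then defines a cochain
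$$\tau'\in\Hom_K\big(\Lambda^{b_r}\p_r\otimes V_\nu,\ L^2(H\bs G)^\infty\big)\quad\text{with}\quad\tau'(Y_\q\otimes v')(1)\neq 0.$$
By Kuga's lemma $\tau'$ is harmonic, so its conjugate Hodge star is closed. Applying (\ref{thom}) to the contraction of this closed form with $\vv'$, we find that the scalar product $(\tau,\tau')$ is a nonzero multiple of the conjugate of $\tau'(Y_\q\otimes v')(1)$. Hence $(\tau_1,\tau')=(\tau,\tau')\neq 0$.
\end{proof}

We deduce the archimedean statement that we need.

\begin{thm}\label{arch}
Let $\lambda$ be pure, $\pi$ attached to $\lambda$, and $t=t_\lambda$. Let $\omega\in H^{b_n}(\W(\pi)\otimes V_\lambda^u)$ be a signed class, and set $W_\omega=\vv_t(\omega(Y_{L_n}))$. There is a character $\chi$ of $H_n$, equal to $|\det h_1|^t|\det h_2|^{-t}$ on $H_n^0$, such that $\ell(W_\omega,\chi)\neq 0$.
\end{thm}
\begin{proof}
We first treat the case where $\lambda$ has weight $0$, with $0$ in place of $t$ and the $H_n$-invariant form $\vv_0$ in place of $\vv_t$. Multiplying Whittaker functions by $\sgn\circ\det$ changes the sign of $\omega$, and it only twists the character $\chi$ that we seek. So we may assume that $\omega$ has sign $(-1)^n$. Let
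$$\nu=(\lambda_1,\dots,\lambda_m,-\lambda_m,\dots,-\lambda_1)\quad\text{or}\quad\nu=(\lambda_1,\dots,\lambda_{m-1},0,-\lambda_{m-1},\dots,-\lambda_1)$$
according as $n$ is odd or even. It interlaces $\lambda$, so $V_\nu$ is a quotient of $V_\lambda$, and $\vv'$ pulls back to an $L_n$-invariant form $\vv$ on $V_\lambda$.

Let $\Lambda$ be the evaluation at the identity on $E$, and $B$ the form (\ref{B}). The restriction of $\Lambda$ to $\sigma$ is nonzero, hence so is that of $\Lambda^\psi$ by Proposition \ref{transform}. Taking $W$ with small support on $N_r\bs G_r$, we see that $B$ is nonzero on $\pi\times\sigma$. By Lemma \ref{harmonic}, the continuity of $B$, and Theorem \ref{sun},
$$\langle\omega,\tau\rangle_B=\langle\omega,\tau_1\rangle_B\neq 0.$$
On the other hand, define a form $\beta$ on $G_r/O(r)$ by $\beta(g\cdot Y)=(\ell(.,o)\otimes\vv)(g\cdot\omega(Y))$ for $g\in G_r^0$. It is closed and $H_r^0$-invariant. By (\ref{unfold}), the number $\langle\omega,\tau\rangle_B$ is a multiple of the left side of (\ref{thom}). We conclude that
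\begin{equation}\label{first}
\ell\big(\vv(\omega(Y_{L_n})),o\big)\neq 0.
\end{equation}

We next replace $\vv$ by $\vv_0$. The map $W\mapsto f_W$ is an $H_n^0$-morphism from $\pi$ to the space $I$ of smooth functions on $\R^a-\{0\}$ which are positively homogeneous of degree $0$. The space $I$ is a sum of two degenerate principal series, both with the infinitesimal character of the trivial representation. The left side of (\ref{first}) is obtained from the $L_n^0$-invariant form $f\otimes v\mapsto f(e)\vv(v)$ on $I\otimes V_\lambda$. So it depends only on the image of $\omega$ in the relative Lie algebra cohomology of $H_n^0/\R_+$ with values in $I\otimes V_\lambda$. By Wigner's lemma (\cite{BW}, I.4.1), only the $H_n$-fixed line of $V_\lambda$ contributes to this cohomology. We may thus compose $\vv$ with the projection onto this line, which turns it into a multiple of $\vv_0$. This settles the first case. After a twist by a power of the determinant, it proves the theorem whenever $t_\lambda=0$, in particular for odd $n$.

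For $n$ even and $\lambda$ arbitrary, we use translation functors, as in \cite{S1}. Let $\pi'$ be attached to $2\lambda$, and write $V=V_\lambda^u$. Then $\pi$ is a direct summand of $\pi'\otimes V$ (\cite{KV}, Chapter VII). So $\omega$ gives a signed class $\omega'$ in $H^{b_n}(\pi'\otimes V\otimes V)$, and by Wigner's lemma this space is $H^{b_n}(\pi'\otimes V^u_{2\lambda})$. The form $\vv_{-t}\otimes\vv_t$ is $H_n^0$-invariant. Its restriction to the Cartan component $V_{2\lambda}^u$ is nonzero, being a product of two nonzero sections on the flag variety. The first case, applied to the twist of weight $0$ of $2\lambda$, gives a character $\chi'$ of $H_n/H_n^0$ such that
$$(\ell(.,\chi')\otimes\vv_{-t}\otimes\vv_t)(\omega'(Y_{L_n}))\neq 0.$$
This says that the restriction of $\ell(.,\chi')\otimes\vv_{-t}$ to $\pi$ does not vanish on $W_\omega$. This restriction lies in $\Hom_{R_n}(\pi,\chi^{-1})$ for a character $\chi$ as in the statement. By Corollary \ref{mult1}, it is a multiple of $\ell(.,\chi)$.
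\end{proof}

\section{Periods over Levi subgroups}

In this section $F$ is a number field, and $\pi$ is a unitary cuspidal representation of $G_n(\A)$, with central character $\omega_\pi$.

\subsection{Vanishing for large blocks}

The first assertion below is essentially in \cite{AGR} and \cite{FJ}. We obtain both from the Godement-Jacquet theta series, in the spirit of \cite{GT}.

\begin{prop}\label{vanishing}
Let $n/2\leq k<n$, let $\eta$ be a Hecke character, and set $Q(\varphi)=\int_{[G_k]}\varphi(g)\eta(\det g)dg$ for $\varphi\in\pi$. If $k>n/2$, then $Q=0$. If $k=n/2$, $\eta$ is unitary and $L(1/2,\pi\otimes\eta)=0$, then $Q=0$.
\end{prop}
\begin{proof}
Set $j=n-k$. The group $G_n$ acts on pairs of matrices $(x,y)$ of sizes $j\times n$ and $n\times j$, by $(xg,g^{-1}y)$. The closed subvariety $xy=I_j$ is $G_k\bs G_n$. A function $f\in\sm_c(G_k(\A)\bs G_n(\A))$ extends to a Schwartz function $\Phi$ of $(x,y)$. Multiplying by a cut-off function of $xy$, we may assume that $\Phi(x,y)=0$ when $xy$ is rational and different from $I_j$. Let $\widehat\Phi$ be the Fourier transform of $\Phi$ in $y$, viewed as a function on $2j\times n$ matrices. By unfolding and Poisson summation,
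\begin{align*}
\int_{G_k(\A)\bs G_n(\A)}f(g)\eta(\det g)Q(\pi(g)\varphi)dg&=\int_{[G_n]}\varphi(g)\eta(\det g)\sum_{x,y}\Phi(xg,g^{-1}y)\,dg\\
&=\int_{[G_n]}\varphi(g)\eta(\det g)|\det g|^j\sum_{\gamma\in M_{2j\times n}(F)}\widehat\Phi(\gamma g)\,dg.
\end{align*}
As $f$ is arbitrary, it suffices to show that the last integral vanishes. Integrate first with $|\det g|$ fixed. A matrix $\gamma$ of rank $<n$ is fixed by the unipotent radical of a proper parabolic subgroup, so its orbit contributes $0$ by cuspidality. This proves the first assertion, since then $2j<n$.

If $2j=n$, what remains is the value at $s=1/2$ of the entire function defined for large $Re(s)$ by
$$\int_{G_n(\A)}\widehat\Phi(g)\varphi(g)\eta(\det g)|\det g|^{s+(n-1)/2}dg,$$
see \cite{GJ}. For a large finite set $T$, it is the product of $L^T(s,\pi\otimes\eta)$ and of the same integral over $G_n(F_T)$. By \cite{DM}, $\widehat\Phi_T$ is a finite sum of left convolutions of Schwartz functions by elements of $\sm_c(G_n(F_T))$. So the latter integral is a finite sum of Godement-Jacquet integrals of smooth coefficients of $\pi_T\otimes\eta_T$. These converge for $Re(s)\geq 1/2$, because the $\pi_v$ are generic and unitary. The second assertion follows.
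\end{proof}

\subsection{Non-vanishing for three blocks}

For a pair $\chi$ of Hecke characters and $\varphi\in\pi$, we consider the absolutely convergent period
$$P(\varphi,\chi)=\int_{[H_{n-1}]}\varphi(h)\chi(h)dh.$$
We do not factor it as an Euler product. Instead we show that $\ell$ provides a sufficient condition for its non-vanishing, with prescribed vectors at finitely many places.

\begin{thm}\label{global}
Let $\chi$ have exponent $t\geq 0$, and suppose that $L(\kappa,\pi\otimes\chi_1)\neq 0$, which is automatic if $n$ is odd or if $t\geq 1/2$. Let $S$ be a finite set of places containing the archimedean ones. For $v\in S$, let $W_v\in\W(\pi_v)$ satisfy $\ell(W_v,\chi_v)\neq 0$. Suppose that $\Hom_{H_n}(\pi_{v_1},\chi_{v_1}^{-1})=0$ for some place $v_1\notin S$. Then there is a factorisable $\varphi\in\pi$, with components $W_v$ at the places of $S$, such that $P(\varphi,\chi)\neq 0$.
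\end{thm}
\begin{proof}
As $\ell$ is nonzero at every place, we may enlarge $S$ so that all data are unramified outside $T=S\cup\{v_1\}$. We assume that $P(\varphi,\chi)=0$ for all $\varphi$ as in the statement, and seek a contradiction.

The group $H_n$ acts on pairs $(x,y)$, made of a row and a column of length $a$, by $(xh_*,h_*^{-1}y)$. For $\gamma\neq 0$ it is transitive on the quadric $xy=\gamma$, and the stabiliser of $p_\gamma=(e,\gamma\,{}^te)$ is $H_{n-1}$. We choose local Schwartz functions $\Phi$ of $(x,y)$. We write $\widehat\Phi(x,x')$ for the Fourier transform in $y$, and $\Psi(x)=\widehat\Phi(x,0)$.

\emph{At $v\in S$.} By \cite{DM}, we can write $W_v$ as a finite sum $\sum_i\int\phi_i(h)\chi(h)\pi_v(h)W_{v,i}\,dh$, with $\phi_i\in\sm_c(H_n(F_v))$. Take a nonzero function $c_v\geq 0$ in $\sm_c(F_v^*)$. Define $\Phi_{v,i}$, with compact support in the open set $xy\neq 0$, by
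$$\Phi_{v,i}(p_\gamma h)=c_v(\gamma)\int_{H_{n-1}(F_v)}\phi_i(h'h)dh'.$$
Then for every $\Lambda\in\Hom_{H_{n-1}}(\pi_v,\chi_v^{-1})$, we have
\begin{equation}\label{smoothing}
\sum_i\int_{H_{n-1}\bs H_n}\Phi_{v,i}(p_\gamma h)\chi(h)\Lambda(\pi_v(h)W_{v,i})dh=c_v(\gamma)\Lambda(W_v).
\end{equation}
In the coordinates $(\gamma,h)$, the measure $dx\,dy$ is a multiple of $|\gamma|^ad^*\gamma\,dh$. So by (\ref{Zzero}), and (\ref{smoothing}) with $\Lambda=\ell(.,\chi_v)$, the sum $\sum_iZ(0,W_{v,i},\Psi_{v,i})$ is a positive multiple of $\ell(W_v,\chi_v)$. In particular it is nonzero.

\emph{At $v_1$.} If all the functions $f_W$ were constant, then $\ell$ would be $H_n$-equivariant, against our hypothesis. So by (\ref{Zzero}) there are $W_{v_1}$, and $\Psi_{v_1}\in\sm_c(F_{v_1}^a-\{0\})$ of integral zero, such that $Z(0,W_{v_1},\Psi_{v_1})\neq 0$. We let $\Phi_{v_1}$ be the product of $\Psi_{v_1}(x)$ and of a Schwartz function of $y$ of integral $1$.

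\emph{Outside $T$.} We take the normalised spherical Whittaker functions, and we fix a place $v_2\notin T$, with uniformiser $\varpi$. For $v\neq v_2$, let $\widehat\Phi_v$ be the characteristic function of $\mathfrak O_v^a\times\mathfrak O_v^a$. At $v_2$, let it be that of $\mathfrak O_{v_2}^a\times\varpi^k\mathfrak O_{v_2}^a$, for an integer $k\geq 0$.

Taking products, we obtain finitely many forms $\varphi_i\in\pi$ and Schwartz functions $\Phi_{i,k}$, where $i$ is now a multi-index. The associated functions $\Psi_i$ do not depend on $k$, and satisfy $\Psi_i(0)=\int\Psi_i=0$. Set
$$I_k=\sum_i\int_{[H_n]}\varphi_i(h)\chi(h)\sum_{x,y}\Phi_{i,k}(xh_*,h_*^{-1}y)\,dh,$$
where $x$ and $y$ run over rational vectors. Only pairs with $xy\neq 0$ contribute. Write $h=zh'$ with $z\in\R_+$ and $|\det h'|=1$. As $x$ and $y$ are both nonzero, the sum of the absolute values of the terms is
\begin{equation}\label{majorant}
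O\big(\|h'\|^{A'}\min(z,z^{-1})^{A}\big)
\end{equation}
for every $A>0$, with $A'$ depending on $A$. By the rapid decay of $\varphi_i$, we may therefore unfold:
$$I_k=\sum_{\gamma\in F^*}\sum_i\int_{H_{n-1}(\A)\bs H_n(\A)}\Phi_{i,k}(p_\gamma h)\chi(h)P(\pi(h)\varphi_i,\chi)dh.$$
Apply (\ref{smoothing}) at each place of $S$ in turn. The integrations at $S$ and the sum over $i$ leave only periods of forms whose components at $S$ are the $W_v$. Hence $I_k=0$ for all $k$.

On the other hand, Poisson summation in $y$ gives
$$I_k=\sum_i\int_{[H_n]}\varphi_i(h)\chi(h)|\det h_*|\sum_{x'}\mathbf 1_k(x'h_*)\,\Theta_i(h,x')\,dh,\qquad\Theta_i(h,x')=\sum_x\widehat\Phi_{i,0}(xh_*,x'h_*),$$
where $\mathbf 1_k$ is the characteristic function of the vectors whose component at $v_2$ lies in $\varpi^k\mathfrak O_{v_2}^a$. The sum $\sum_{x'}|\Theta_i(h,x')|$ also satisfies the bound (\ref{majorant}). For $z\geq 1$, this is because the terms with $x=0$ vanish. For $z\leq 1$, we apply Poisson summation in $x$, and the terms of frequency zero vanish since $\int\Psi_{v_1}=0$. We can thus let $k$ tend to infinity, by dominated convergence. Only $x'=0$ survives, and we obtain
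$$\sum_iZ(0,\varphi_i,\Psi_i)=\lim_{k\to\infty}I_k=0.$$

But by Proposition \ref{BF},
$$\sum_iZ(s,\varphi_i,\Psi_i)=L^T(\kappa+s,\pi\otimes\chi_1)\,L^T(1+2s,\pi,\Lambda^2\otimes\chi_1\chi_2)\,Z_T(s),$$
where $Z_T$ is holomorphic near $Re(s)\geq 0$, and $Z_T(0)\neq 0$ by our choices. The first factor does not vanish at $s=0$ by hypothesis. Neither does the second, by Shahidi's theorem, as $\chi_1\chi_2$ is unitary. This is the desired contradiction.
\end{proof}

\subsection{The cuspidal classes detected by modular symbols}

We return to $F=\Q$ and to the notations of Section \ref{symbols}. Dirichlet characters are viewed as Hecke characters of finite order, and the parity of such a character $\xi$ is $\xi_\infty(-1)$. Combining the preceding results gives our main theorem.

\begin{thm}\label{main}
Let $n\geq 3$ and $V=V_\lambda$.
\begin{enumerate}
\item If a proper Levi subgroup $L$ is neither conjugate to $L_n$ nor of type $(n/2,n/2)$, then its modular symbols vanish on the cuspidal cohomology.
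\item If $n$ is odd, or if $n=2m$ and $\lambda_m>\lambda_{m+1}$, then the subspace $\K_{L_n}$ of $H^{b_n}_{cusp}(V)$ is zero.
\item If $n=2m$ and $\lambda_m=\lambda_{m+1}$, then $\K_{L_n}$ is the sum of the $\Pi_f^\epsilon$ such that $L(1/2,\pi\otimes\xi)=0$ for every Dirichlet character $\xi$ of parity $\epsilon(-1)^{m-1+\lambda_m}$.
\end{enumerate}
\end{thm}
\begin{proof}
If $L$ has a block of size $>n/2$, then the periods (\ref{period}) vanish, by Proposition \ref{vanishing} applied to this block. Among the other partitions $(n_i)$ of $n$, apart from $(n/2,n/2)$, the type of $L_n$ is the largest for the dominance order. It is therefore the only one which maximises the dimension $\sum n_i(n_i+1)/2-1$ of $X_L$. The maximum is $b_n$, and there is no cuspidal cohomology in lower degree. This proves the first assertion.

By Lemma \ref{dictionary}, the space $\K_{L_n}$ is a sum of some of the modules $\Pi_f^\epsilon$. So we fix a nonzero $\Pi_f^\epsilon$, given by a signed class $\omega$ at infinity, and we must decide whether one of its periods (\ref{period}) is nonzero.

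Suppose that one of them is, and that we are in the third case. Let $\det^j$ and $\xi_1\circ\det$ be the restrictions of $\mu$ and $\xi$ to the block of $L_n$ on the odd indices, which has size $m$. The branching rule from $G_{2m}$ to $G_m$ gives $\lambda_m\geq j\geq\lambda_{m+1}$, so $j=\lambda_m=w/2$. By Proposition \ref{vanishing}, we must have $L(1/2,\pi\otimes\xi_1)\neq 0$. Moreover $\iota$ lies in this block. It acts by $(-1)^{m-1}$ on $Y_{L_n}$ and by $(-1)^j$ on $\vv$, hence by $\epsilon(-1)^{m-1+j}$ on $\varphi$. So this number is the parity of $\xi_1$, and we get one inclusion in the third assertion.

For the other inclusion, and for the second assertion, set $t=t_\lambda$, and let $W_\omega$ and $\chi_\infty$ be given by Theorem \ref{arch}. We look for Dirichlet characters $\xi_1$ and $\xi_2$ such that $\chi=(\xi_1|.|^t,\xi_2|.|^{-t})$ has archimedean component $\chi_\infty$, which prescribes their parities. In the second case, either $n$ is odd or $t\geq 1/2$, so $L(\kappa,\pi\otimes\chi_1)\neq 0$ for any $\xi_1$. In the third case $t=0$. As $\ell(W_\omega,\chi_\infty)\neq 0$, the action of $\iota$ on $W_\omega$ shows as above that the prescribed parity of $\xi_1$ is $\epsilon(-1)^{m-1+\lambda_m}$. We then assume that $L(1/2,\pi\otimes\xi_1)\neq 0$ for some $\xi_1$ of this parity, and take this character.

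In both cases, we choose $\xi_2$ of the prescribed parity such that the character $\omega_\pi\chi_1^a\chi_2^m$ is nontrivial. It is nontrivial at some finite place $v_1$, and the action of the centre shows that $\Hom_{H_n}(\pi_{v_1},\chi_{v_1}^{-1})=0$. Theorem \ref{global}, with $S=\{\infty\}$, now gives $\varphi\in\pi$ with archimedean component $W_\omega$ and $P(\varphi,\chi)\neq 0$. The form $\varphi|\det|^{-w/2}$ is $\vv_t(\omega'(Y_{L_n}))$ for a class $\omega'\in\Pi_f^\epsilon$. Extend $(\xi_1,\xi_2)$ from $H_{n-1}$ to a character $\xi$ of finite order of $L_n=H_{n-1}\times Z_n$, so that the integrand of (\ref{period}) is invariant under the centre. For $g=1$ and $\vv=\vv_t$, the period (\ref{period}) of $\omega'$ is then a positive multiple of $P(\varphi,\chi)$. Thus $\omega'\notin\K_{L_n}$.
\end{proof}

The result holds at each fixed level. Indeed, let $\Gamma$ be a torsion-free congruence subgroup of $SL(n,\Z)$, and $\alpha$ a $\Gamma$-invariant cuspidal harmonic form on $X_n$. Choose a compact open subgroup $C$ of $G_n(\A_f)$ whose rational elements of positive determinant lie in $\Gamma$. Extending $\alpha$ by zero to the other components of level $C$, we get a class $\omega$ for which each $\omega_g$ is either zero or a rational translate of $\alpha$. So if the integrals of $\alpha$ over the symbols of $\Gamma\bs X_n$ of the type of $L_n$ all vanish, then $\omega\in\K_{L_n}$. Moreover, by \cite{RY}, every unitary cuspidal representation of $G_4$ over $\Q$ has twists by Dirichlet characters of both parities with nonzero central value. We obtain the following.

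\begin{cor}
Suppose that $n$ is odd, or that $n=4$, or that $n=2m$ and $\lambda_m>\lambda_{m+1}$. Then for every torsion-free congruence subgroup $\Gamma$ of $SL(n,\Z)$, the modular symbols of $\Gamma\bs X_n$ of type $(m,n-m-1,1)$ span the dual of $H^{b_n}_{cusp}(\Gamma,V_\lambda)$.
\end{cor}

\subsection{Non-vanishing of central values}

We end with another consequence of Theorem \ref{global}, over any number field. We say that a cuspidal representation $\sigma$ of $G_{2m}(\A)$ is of symplectic type if its partial exterior square $L$-function has a pole at $1$. It is then self-dual.

\begin{thm}\label{central}
Let $\pi$ be a unitary cuspidal representation of $G_{2m+1}(\A)$, with $m\geq 1$, and let $\eta$ be a unitary Hecke character. If $\pi$ is self-dual, assume that $\eta\neq\omega_\pi$. Let $v_0$ be a finite place, and $\rho$ a cuspidal representation of $G_{2m}(F_{v_0})$ with a Shalika model. Then there is a cuspidal representation $\sigma$ of $G_{2m}(\A)$ of symplectic type, with $\sigma_{v_0}$ an unramified twist of $\rho$, such that
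$$L(1/2,\pi\times\sigma)\,L(1/2,\sigma\otimes\eta)\neq 0.$$
\end{thm}
\begin{proof}
Set $n=2m+1$, $r=2m$ and $\chi=(\eta,\eta^{-1})$. We first find a finite place $v_1\neq v_0$ as in Theorem \ref{global}. If $\omega_\pi\eta\neq 1$, the action of the centre provides one. By the functional equation, the conclusion is unchanged when $\eta$ is replaced by $\eta^{-1}$, so we are left with the case $\eta=\eta^{-1}=\omega_\pi$. Then $\pi$ is not self-dual, so infinitely many of the $\pi_v\otimes\eta_v$ are not self-dual. By \cite{JR}, these have no nonzero $H_n$-invariant linear form.

By \cite{M}, Proposition 2.1, there is a nonzero $\Lambda\in\Hom_{H_r}(\rho,\chi_{v_0})$. By Remark \ref{padic}, there is $f\in\rho$ with $\Lambda^\psi(f)\neq 0$. The function equal to $\overline{\Lambda^\psi(gf)}$ when $|\det g|=1$, and to $0$ otherwise, lies in $\sm_c(N_r\bs G_r,\psi)$. It is thus the restriction of some $W\in\W(\pi_{v_0})$, and $B(W,f)>0$. By (\ref{unfold}), a translate $W_{v_0}$ of $W$ under $G_r$ satisfies $\ell(W_{v_0},\chi_{v_0})\neq 0$. Restriction to $G_r$ is injective on $\W(\pi_{v_0})$ by \cite{BZ}, and $\rho$ is unitary and self-dual. So $W_{v_0}$ lies in the Bernstein component of $\rho$ of the $G_r$-module $\pi_{v_0}$.

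Theorem \ref{global} gives $\varphi\in\pi$, with component $W_{v_0}$ at $v_0$, such that $P(\varphi,\chi)\neq 0$. The function $\varphi_1(g)=\int_{[Z_r]}\varphi(zg)dz$ on $[G_r]$ decays rapidly modulo the centre, with all its derivatives. It is cuspidal because of its behaviour at $v_0$. Its expansion along the cuspidal representations converges in the space of smooth vectors of $L^2_{cusp}$, on which the period against $\chi$ over $[H_r]$ modulo the centre is continuous. This period of $\varphi_1$ is $P(\varphi,\chi)$. Hence it is nonzero on the projection of $\varphi_1$ to some $\sigma$, and $\sigma_{v_0}$ is an unramified twist of $\rho$. By \cite{FJ}, the non-vanishing of this period implies that $\sigma$ is of symplectic type and that $L(1/2,\sigma\otimes\eta)\neq 0$. Finally $\varphi_1$ is not orthogonal to $\sigma\simeq\sigma^\vee$. So a global Rankin-Selberg integral of $\pi\times\sigma$ is nonzero at $s=1/2$, and therefore $L(1/2,\pi\times\sigma)\neq 0$.
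\end{proof}

\end{document}
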